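\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}

\newcommand{\pf}{\noindent{\sc Proof.}\ }
\newcommand{\boom}{\quad$\blacksquare$\vskip9pt}
\newcommand{\LA}{$\mathcal{LA}$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Exp}{\mathop{\rm Exp}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\tp}{\mathsf{t}}
\newcommand{\bt}{\mathsf{b}}
\newcommand{\lf}{\mathsf{l}}
\newcommand{\rt}{\mathsf{r}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\gpd}{\rightrightarrows}
\let\phi=\varphi
\let\Ga=\Gamma
\let\Om=\Omega
\let\da=\partial

\begin{document}

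\title{{\bf INTEGRABILITY OF DOUBLE LIE ALGEBROIDS}
\thanks{{\em Mathematics Subject Classification.}
Primary 58H05. Secondary 17B62, 22A22, 53D17.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{INTRODUCTION}

A double Lie groupoid can be differentiated twice. The first
differentiation gives an \LA-groupoid \cite{M92}, and the second gives a
double vector bundle $(\A;A^H,A^V;M)$ with a Lie algebroid structure on
each of its four sides \cite{M00}. Mackenzie \cite{Notions} found the
compatibility conditions between these structures and took them as the
definition of a {\em double Lie algebroid}. He proved that every double Lie
groupoid gives rise to one \cite[4.5]{Notions}, and that the notion
contains both Lie bialgebroids and matched pairs of Lie algebroids
\cite[5.2, 6.7]{Notions}. Equivalent definitions were later given in
\cite{Voronov} and \cite{GJMM}.

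This paper is concerned with the converse of the first of these results:
which double Lie algebroids come from double Lie groupoids? For ordinary
Lie algebroids the question was settled by Crainic and Fernandes
\cite{CF}, who showed that integrability is equivalent to the locally
uniform discreteness of certain monodromy groups.

For double structures the first answer was that of Lu and Weinstein
\cite{LW}, who integrated every Lie bialgebra to a symplectic double
groupoid. \'Alvarez \cite{Alvarez:transitive} extended their construction
to Lie bialgebroids whose Courant algebroid is transitive and has
integrable Atiyah algebroid. In general the problem divides into two steps.
The first was carried out by Bursztyn, Cabrera and del Hoyo \cite{BCH}:
if the Lie algebroid $\A\to A^V$ is integrable, then its source--simply
connected integration is an \LA-groupoid $\Om\gpd A^V$, lying over a Lie
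groupoid $H\gpd M$.

The second step, from $\Om$ to a double Lie groupoid, has been the
difficult one; see \cite{M15}. The source--simply connected integration of
the Lie algebroid $\Om\to H$ need not carry a second multiplication
\cite{Alvarez:leaves}. Stefanini \cite{Stefanini}, \cite{Stefanini:thesis}
showed that it does under lifting conditions on paths and homotopies, which
are far from necessary. He asked whether Poisson groupoids integrate to
symplectic double groupoids, and whether two Poisson groupoids with dual Lie
bialgebroids, both integrable as Poisson manifolds, are always the sides
of one. Angulo \cite{Angulo} has recently integrated several classes of
\LA-groups, and records the general problem as open.

In this paper we give a necessary and sufficient condition for
integrability. Write $K$ for the core of $\A$, write
$\da_H\colon K\to A^H$ and $\da_V\colon K\to A^V$ for the maps induced by
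the anchors, and put
$$
Z_x = \ker(\da_H)_x\cap\ker(\da_V)_x,\qquad x\in M.
$$
We construct canonical {\em monodromy groups} $N_x\subseteq Z_x$ and prove
in Theorem \ref{thm:main} that {\em $\A$ is the double Lie algebroid of a
double Lie groupoid if and only if the Lie algebroids $\A\to A^V$ and
$\Om\to H$ are integrable and the groups $N_x$ are locally uniformly
discrete}. When this is so there is a universal integration $\W$, for which
Lie's second theorem holds. Theorem \ref{thm:LA} is the corresponding
result for arbitrary \LA-groupoids.

In many cases the conditions reduce to the evident ones. We show in
Theorem \ref{thm:dense} that if $Z_x = 0$ for a dense set of $x$, then
$\A$ is integrable as soon as $A^H$ and $A^V$ are. This applies to all
matched pairs, with no completeness assumption.

In \S\ref{sect:bi} we prove that for the cotangent double of a Lie
bialgebroid $(A,A^*)$ the integration $\W$ is symplectic. We thus
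characterize the Lie bialgebroids which come from symplectic double
groupoids. In particular, if the two anchors together span $TM$ over a dense
set, it suffices that $A$ and $A^*$ be integrable. Compared with
\cite{Alvarez:transitive}, this needs only generic transitivity, and
replaces the hypothesis on the Atiyah algebroid by a necessary one.

In \S\ref{sect:ex} we show that the condition on the $N_x$ does not follow
from the other two. A one--parameter family of Poisson structures on the
complex $ax+b$ group answers both of Stefanini's questions in the negative.
A variant gives a double Lie algebroid {\em over a point} which is not
integrable.

The double groupoid $\W$ is defined in \S\ref{sect:W} by generators and
relations, in the spirit of the associative completions of Fernandes and
Michiels \cite{FM}. We study it through manifolds of formal composites,
compared by germs of smooth maps, an idea which we take from the
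bisubmersions of Androulidakis and Skandalis \cite{AS}; see also
\cite{AofBrown}. The new difficulty is the interchange law, which we handle
in Lemma \ref{lem:slide}.

One feature of \cite{CF} has no counterpart here: we do not obtain a
general formula for $N_x$ as a group of periods of a curvature form. In
\S\ref{sect:ex} we compute enough elements of $N_x$ to decide
integrability in the examples, but we do not determine the whole group.

\section{DOUBLE LIE GROUPOIDS AND THEIR INVARIANTS}
\label{sect:prelim}

We begin by fixing conventions. Manifolds are second countable. The base
$M$ is Hausdorff, but other manifolds need not be. We write {\em ssc} for a
Lie groupoid with connected and simply connected source fibres, and define
the Lie algebroid $AG$ by right--invariant vector fields. We use Lie's first
two theorems in the following form \cite{MX}, \cite{MM}. An integrable Lie
algebroid has a unique ssc integration, and its subalgebroids are
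integrable. If $G$ is ssc, each morphism $AG\to AG'$ integrates to a unique
morphism $G\to G'$. The proofs use only foliations and covering spaces, and
do not require the bases to be Hausdorff.

A square $\xi$ in a double groupoid $(S;H,V;M)$ has top and bottom sides
$\tp\xi,\bt\xi\in H$, directed from right to left, and left and right sides
$\lf\xi,\rt\xi\in V$, directed upwards. The horizontal product $\xi*\eta$ is
defined when $\rt\xi = \lf\eta$ and the vertical product $\xi\bullet\eta$
when $\bt\xi = \tp\eta$. The vertical identity on $h\in H$ is $I_h$, the
horizontal identity on $v\in V$ is $J_v$, and the double identity at
$x\in M$ is $1_x$. Each of the four vertices defines a {\em corner map} to a
fibre product $H\times_MV$, recording the two sides which meet there. The
double source map is the corner map $\kappa = (\bt,\rt)$.

\begin{df}
A {\em double Lie groupoid} is a double groupoid in which all four groupoids
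are Lie groupoids and $\kappa$ is a submersion.
\end{df}

All four corner maps are then submersions. Following \cite{Stefanini} and
\cite{Alvarez:leaves} we do not ask, as \cite{M92} does, that $\kappa$ be
surjective; this fails already for the double groupoids of \cite{LW}.

A {\em core element} is a square whose bottom and right sides are
identities. If the bottom right vertex of a core element $c$ is the top left
vertex of $\xi$, put $c\cdot\xi = (c*I_{\tp\xi})\bullet\xi$. This has the
same image under $\kappa$ as $\xi$. Conversely, if
$\kappa\eta = \kappa\xi$ then $\eta = c\cdot\xi$ for a unique core element
\cite{BM}, namely
\begin{equation}                                   \label{eq:ratio}
\eta/\xi = (\eta\bullet\bar\xi)*I_{(\tp\xi)^{-1}},
\end{equation}
where $\bar\xi$ is the vertical inverse.

An {\em \LA-groupoid} is a Lie groupoid $\Om\gpd B$ over a Lie groupoid
$H\gpd M$, in which $\Om\to H$ and $B\to M$ are Lie algebroids, the groupoid
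structure maps are Lie algebroid morphisms, and the source $\tilde s$ is
fibrewise surjective. We write $\tilde t$ for the target. The Lie algebroid
$A_VS$ of $S\gpd H$ is an \LA-groupoid, and the Lie algebroid $\A$ of any
\LA-groupoid $\Om\gpd B$ is a double Lie algebroid with $A^H = AH$ and
$A^V = B$ \cite[4.5]{Notions}. Its core is $K = \ker\tilde s|_M$, and
$\da_H$ and $\da_V$ are the restrictions of the anchor of $\Om$ and of
$\tilde t$. We call an \LA-groupoid, or a double Lie algebroid,
{\em integrable} if it arises in this way from a double Lie groupoid.

\begin{thm}[{\cite[\S5]{BCH}, \cite[3.14]{BCH2}}]  \label{thm:BCH}
Let $\A$ be a double Lie algebroid for which $\A\to A^V$ is an integrable
Lie algebroid. Then its ssc integration $\Om\gpd A^V$ is an \LA-groupoid
over the ssc integration $H$ of $A^H$, with double Lie algebroid $\A$.
Every morphism from $\A$ to the double Lie algebroid of an \LA-groupoid
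$\Om'$ integrates to a unique morphism of \LA-groupoids $\Om\to\Om'$.
\end{thm}

We need two facts about an ordinary Lie algebroid $E$. Fix a frame
$e_1,\dots,e_k$ near a point $x$ of the base. For $u = \sum u_ie_i(y)$ near
$0_x$, let $c_u$ be the integral curve, on $[0,1]$ and starting at $y$, of
the anchor of the section $\sum u_ie_i$. Let $a_u$ be the $E$-path obtained
by evaluating this section along $c_u$. If $E = AG$, then $a_u$ integrates
to a path in $G$ from $1_y$ to an element $\Exp u$, and $\Exp$ is a
diffeomorphism from a neighbourhood of $0_x$ to a neighbourhood of $1_x$.
If $u$ lies in an isotropy Lie algebra, then $a_u$ is constant and $\Exp u$
is the exponential $\exp u$ of the isotropy group.

\begin{lem}                                        \label{lem:small}
Let $\phi\colon E\to AG'$ be a morphism of Lie algebroids and let $u$ be
sufficiently near $0_x$. If $c_u$ is closed, then $u$ lies in an isotropy
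Lie algebra. If in addition $\exp\phi(u)$ is an identity, then
$\phi(u) = 0$.
\end{lem}

\pf
For small $u$ the vector field defining $c = c_u$ has Lipschitz constant
$L<1$ in a convex chart. If $c$ is closed then $\dot c$ has mean zero, so
$$
\max|\dot c|\leq\max_{s,s'}|\dot c(s)-\dot c(s')|
\leq L\max_{s,s'}|c(s)-c(s')|\leq L\max|\dot c|,
$$
and $\dot c = 0$. The second statement holds because $\phi(u)$ is then a
small isotropy element and $\Exp$ is locally injective for $G'$.
\boom

The next result is a small extension of a theorem of Debord \cite{Debord},
which is the case where $\phi$ is the anchor. The argument follows
\cite[\S5]{CF}.

\begin{prop}                                       \label{prop:debord}
Let $E$ be a Lie algebroid on a Hausdorff base. Suppose that some morphism
$\phi\colon E\to AG'$ is injective on the isotropy Lie algebras at a dense
set of points. Then $E$ is integrable.
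\end{prop}

\pf
We use three results from \cite[\S4]{CF}. The homotopy classes of $E$-paths
are the leaves of a foliation of finite codimension. Near $0_x$ the map
$u\mapsto a_u$ is a transversal to it, of complementary dimension. Finally,
$E$ is integrable provided that, for each $x$, no nonzero isotropy element
$u$ near $0_x$ has $a_u$ homotopic to a zero path.

Let $u\in E_y$ be an isotropy element near $0_x$ with $a_u$ homotopic to
$a_{0_y}$. Holonomy along the leaf gives a germ $\theta$ of a diffeomorphism
of $E$ such that $\theta(0_y) = u$ and $a_{\theta(u')}$ is homotopic to
$a_{u'}$ for all $u'$. For $z$ near $y$ the path $a_{\theta(0_z)}$ is
therefore homotopic to zero. By \ref{lem:small}, $\theta(0_z)$ lies in the
isotropy Lie algebra at $z$ and is annihilated by $\phi$. So
$\theta(0_z) = 0_z$ for a dense set of $z$, and $u = 0$.
\boom

\section{THE UNIVERSAL DOUBLE GROUPOID}
\label{sect:W}

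Let $\Om\gpd B$ be an \LA-groupoid over $H\gpd M$. Call an open
neighbourhood $H_0$ of $M$ in $H$ {\em generating} if it is closed under
inversion, generates $H$, and has the following property: any map from $H_0$
to a groupoid which preserves the products $hh'$ with $h,h',hh'\in H_0$
extends to a morphism on $H$. The main case is $H_0 = H$. Smaller
neighbourhoods are needed only in the proof of \ref{thm:dense}.

Fix a generating $H_0$ and assume that the Lie algebroid $\Om|_{H_0}$ is
integrable. Let $\Ga\gpd H_0$ be its ssc integration, with source $\bt$,
target $\tp$, product $\bullet$ and identities $I_h$. The subalgebroid $B$
is then integrable; let $V$ be its ssc integration. The target, source,
identity map and inversion of $\Om\gpd B$ integrate to morphisms
$$
\lf,\rt\colon\Ga\to V,\qquad J\colon V\to\Ga,\qquad\iota\colon\Ga\to\Ga,
$$
with $\lf J = \rt J = \mathrm{id}$, $\iota^2 = \mathrm{id}$, $\iota J = J$
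and $\lf\iota = \rt$. Thus elements of $\Ga$ have four sides. Since
$\tilde s$ is fibrewise surjective, $\rt$ restricts to a submersion between
source fibres, and so $\kappa = (\bt,\rt)$ is a submersion. Using the two
inversions, all four corner maps are submersions.

It follows that $\Ga\times_V\Ga$ is a Lie groupoid on $H_0\times_MH_0$, and
its Lie algebroid consists of the composable pairs in $\Om$. Restrict this
Lie algebroid to the pairs $(h,h')$ with $hh'\in H_0$, and let $\Ga_2$ be
the ssc integration of the restriction. The inclusion and the
multiplication of $\Om$, which is fibrewise surjective, integrate to
$$
\pr = (\pr_1,\pr_2)\colon\Ga_2\to\Ga\times_V\Ga,\qquad m\colon\Ga_2\to\Ga,
$$
where $\pr$ is \'etale and $m$ is a submersion. In general $\pr$ is neither
injective nor surjective, so the horizontal product on $\Ga$ is only
partially defined and is many--valued. Write
$\gamma_1*\gamma_2\rightsquigarrow\gamma$ if some $g\in\Ga_2$ has
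$\pr(g) = (\gamma_1,\gamma_2)$ and $m(g) = \gamma$. The sides of $\gamma$
are then those required of a horizontal product. Integrating the identity
and inverse laws of $\Om$ gives
\begin{equation}                                   \label{eq:triples}
J_{\lf\gamma}*\gamma\rightsquigarrow\gamma,\quad
\gamma*J_{\rt\gamma}\rightsquigarrow\gamma,\quad
\gamma*\iota\gamma\rightsquigarrow J_{\lf\gamma},\quad
I_h*I_{h'}\rightsquigarrow I_{hh'},
\end{equation}
the last whenever $h,h',hh'\in H_0$.

\begin{df}                                         \label{df:W}
The {\em universal double groupoid} $\W$ is the double groupoid with sides
$H$ and $V$ generated by squares $\ev(\gamma)$, for $\gamma\in\Ga$, having
the same sides as $\gamma$ and subject to the relations
$$
\ev(\gamma\bullet\gamma') = \ev(\gamma)\bullet\ev(\gamma'),\qquad
\ev(\gamma) = \ev(\gamma_1)*\ev(\gamma_2)
\ \mbox{ if }\ \gamma_1*\gamma_2\rightsquigarrow\gamma.
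$$
\end{df}

Double groupoids with fixed sides are the algebras of a many--sorted
equational theory, with one sort for each possible boundary, so $\W$ exists.
At present it is only a set. By (\ref{eq:triples}), $\ev$ preserves
identities and inverses of both kinds.

\begin{prop}                                       \label{prop:univ}
Let $S$ be a double Lie groupoid and $\phi\colon\Om\to A_VS$ a morphism of
\LA-groupoids. There is a unique morphism of double groupoids
$\Phi\colon\W\to S$ such that $\Phi\circ\ev\colon\Ga\to S$ is the Lie
groupoid morphism integrating $\phi|_{H_0}$.
\end{prop}

\pf
Let $\Phi_0\colon\Ga\to S$ integrate $\phi|_{H_0}$, and integrate $\phi|_B$
likewise. By uniqueness of integrations, $\Phi_0$ respects sides. Also
$\Phi_0m$ and $\Phi_0\pr_1*\Phi_0\pr_2$ are morphisms $\Ga_2\to S$ with the
same derivative, and so are equal. Now pull $S$ back to a double groupoid
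with sides $H$ and $V$ and apply \ref{df:W}.
\boom

A {\em word} is a manifold obtained from copies of $\Ga$ by finitely many of
the operations
$$
P*Q = \{(p,q)\mid\rt p = \lf q\},\qquad
P\bullet Q = \{(p,q)\mid\bt p = \tp q\}.
$$
Each word has an evaluation map $\ev_P\colon P\to\W$, and the sides of $p$
are by definition those of $\ev_P(p)$. Words are indeed manifolds, because
their corner maps are submersions. For if this holds for $P$ and $Q$, then
$\kappa$ on $P*Q$ is the composite of the submersions
$$
(p,q)\mapsto(\bt p,q)\mapsto(\bt p,\bt q,\rt q)\mapsto(\bt p\,\bt q,\rt q),
$$
and the other cases are symmetric. Reversing the order of factors and
inverting each one gives, for each word $P$, a word $\bar P$ and a
diffeomorphism $p\mapsto\bar p$ which covers vertical inversion in $\W$.
The same holds for horizontal inversion.

For pointed manifolds with maps to $\W$, write $(P,p)\leq(Q,q)$ if there is
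a smooth germ $(P,p)\to(Q,q)$ commuting with the maps to $\W$. Write
$(P,p)\simeq(Q,q)$ if there are such germs in both directions. The
remainder of the section is devoted to the following result.

\begin{thm}                                        \label{thm:lift}
Every element of $\W$ is the value of a point of some word. If $P$ and $Q$
are words and $\ev_P(p) = \ev_Q(q)$, then $(P,p)\simeq(Q,q)$.
\end{thm}

Let $\W'$ be the set of $\simeq$ classes of pointed words. The operations
$*$ and $\bullet$ are associative and preserve $\leq$, so they descend to
$\W'$. We will show that $\W'$ is a double groupoid.

Write $[\gamma]$ for the class of $(\Ga,\gamma)$. A submersion commuting
with the maps to $\W$ gives an equivalence, by means of a local section. We
apply this to the multiplication of $\Ga$, to $\pr$ and to $m$, and obtain
\begin{equation}                                   \label{eq:gen}
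[\gamma]\bullet[\gamma'] = [\gamma\bullet\gamma'],\qquad
[\gamma_1]*[\gamma_2] = [\gamma]
\ \mbox{ if }\ \gamma_1*\gamma_2\rightsquigarrow\gamma.
\end{equation}
By (\ref{eq:triples}) the classes $[\gamma_1]*\dots*[\gamma_n]$ therefore
form a groupoid under $*$, with identities $\bJ_v = [J_v]$. Since $H_0$ is
generating, $h\mapsto[I_h]$ extends to a morphism $h\mapsto\bI_h$ from $H$
into this groupoid. We have
\begin{equation}                                   \label{eq:units}
\bI_h*\bI_{h'} = \bI_{hh'},\qquad\bJ_v\bullet\bJ_{v'} = \bJ_{vv'},\qquad
\bI_{1_x} = \bJ_{1_x}.
\end{equation}

If $h = h_1\cdots h_n$ with $h_i\in H_0$, then $\bI_h$ is represented by
$U = \Ga*\dots*\Ga$, pointed at $(I_{h_1},\dots,I_{h_n})$. Vertical
inversion maps this pointed word to itself. Moreover the factorization of
$h$ extends smoothly to nearby elements, so $I\colon H\to\W$ factors
smoothly through $U$ near $h$. Inserting identities therefore gives, for
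any class $X$,
$$
X\leq\bI\bullet X,\qquad X\leq X\bullet\bI,\qquad
X\leq\bJ*X,\qquad X\leq X*\bJ,
$$
with the appropriate subscripts. Call $X$ {\em unital} if the four reverse
inequalities also hold. By (\ref{eq:triples}) and (\ref{eq:gen}), each
$[\gamma]$ is unital.

Now consider pointed words whose base points form a composable array
$$
\begin{matrix}P_1&P_2\\P_3&P_4\end{matrix}
$$
and let $D$ be the set of all composable arrays $(p_1,p_2,p_3,p_4)$. This is
a manifold, since it is obtained from $P_1*P_2$ by attaching $p_3$ along a
side map and then $p_4$ along a corner map. It is contained in both of
$$
R = (P_1*P_2)\bullet(P_3*P_4),\qquad
C = (P_1\bullet P_3)*(P_2\bullet P_4),
$$
so $D\leq R$ and $D\leq C$.

\begin{lem}                                        \label{lem:slide}
If the two entries in one of the rows are unital, then $R\leq D$. If the
two entries in one of the columns are unital, then $C\leq D$.
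\end{lem}

\pf
Suppose that $P_1$ and $P_2$ are unital, and let $v$ be the common side of
their base points. A point of $R$ satisfies
$\bt p_1\,\bt p_2 = \tp p_3\,\tp p_4$. Put $k = (\bt p_1)^{-1}\,\tp p_3$,
which at the base point is an identity. The corner map $(\bt,\lf)$ of $\Ga$
has a local section through $J_v$. So near the base point of $R$ we can
choose $\epsilon\in\Ga$ smoothly, equal to $J_v$ at the base point, with
$\bt\epsilon = k$ and $\lf\epsilon = \rt p_1$. By unitality there are
$p_1'\in P_1$ and $p_2'\in P_2$, depending smoothly on the point of $R$ and
preserving base points, with values
$$
\ev_{P_1}(p_1)*\ev(\epsilon)\qquad\mbox{and}\qquad
\ev(\iota\epsilon)*\ev_{P_2}(p_2).
$$
Then $\rt p_1' = \lf p_2'$, $\bt p_1' = \tp p_3$ and
$\bt p_2' = k^{-1}\bt p_2 = \tp p_4$. Thus $(p_1',p_2',p_3,p_4)$ lies in
$D$, and it has the same value as $(p_1,p_2,p_3,p_4)$. The case of the
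bottom row is the reflection of this.

For a column, transpose the argument. Here $\epsilon$ is taken in the word
$U$ representing $\bI_h$, where $h$ is the common side of the two base
points. As noted above, the corner maps of $U$ are submersions and $U$ is
preserved by vertical inversion.
\boom

\noindent{\sc Proof of Theorem \ref{thm:lift}.}
We first show that if $X$ and $Y$ are unital, so is $X*Y$. The laws for
$\bJ$ follow from associativity. If $h$ and $h'$ are the top sides of $X$
and $Y$, then (\ref{eq:units}) and \ref{lem:slide}, applied to the bottom
row, give
$$
\bI_{hh'}\bullet(X*Y) = (\bI_h*\bI_{h'})\bullet(X*Y)\leq D
\leq(\bI_h\bullet X)*(\bI_{h'}\bullet Y) = X*Y.
$$
The law for $\bI$ on the other side is similar. The transposed argument
shows that $X\bullet Y$ is unital. So all classes are unital, and
\ref{lem:slide} now gives the interchange law in $\W'$.

Each $[\gamma]$ is invertible for both products. A horizontal product of
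horizontally invertible classes is horizontally invertible. So is a vertical
product of such classes, by the interchange law and (\ref{eq:units}). The
same holds with the directions exchanged. Hence $\W'$ is a double groupoid
with sides $H$ and $V$.

By (\ref{eq:gen}) there is a morphism $\W\to\W'$ sending $\ev(\gamma)$ to
$[\gamma]$. It is surjective, since each class is a product of classes
$[\gamma]$. Its composite with evaluation $\W'\to\W$ fixes the generators,
and so is the identity. Thus evaluation is a bijection $\W'\to\W$.
\boom

\section{MONODROMY AND INTEGRABILITY}
\label{sect:main}

We keep the notation of \S\ref{sect:W}. The space $Z_x$ consists of the
elements of $\Om$ over $1_x$ which are annihilated by the anchor, by
$\tilde s$ and by $\tilde t$. It is a subalgebra of the isotropy Lie algebra
at $1_x$. The multiplication of $\Om$ restricts to the addition
$Z_x\oplus Z_x\to Z_x$, which is therefore a Lie algebra morphism, and so
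$Z_x$ is abelian. Hence
$$
N_x = \{z\in Z_x\mid\ev(\exp z) = 1_x\}
$$
is a subgroup of $Z_x$.

\begin{df}
The {\em monodromy groups} of $\Om$ are the groups $N_x$ obtained with
$H_0 = H$. The groups $N_x$ are {\em locally uniformly discrete} if some
neighbourhood of the zero section of $K$ contains no nonzero element of any
$N_x$.
\end{df}

Suppose that $\gamma = \Exp u$ is near $1_x$ in $\Ga$ and that its four
sides are identities. Applying \ref{lem:small} to
$(\tilde s,\tilde t)\colon\Om\to B\times B$, we find that
\begin{equation}                                   \label{eq:expZ}
\gamma = \exp u\quad\mbox{with $u\in Z_y$ for some $y\in M$.}
\end{equation}
Therefore the $N_x$ are locally uniformly discrete if and only if the
following holds.
\begin{itemize}
\item[$(\ast)$] Each $1_x$ has a neighbourhood in $\Ga$ in which
$\ev(\gamma)$ is a double identity only when $\gamma$ is.
\end{itemize}

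\begin{prop}                                       \label{prop:smooth}
If $(\ast)$ holds, then $\W$ is a double Lie groupoid, each $\ev_P$ is a
submersion, and $\ev\colon\Ga\to\W$ is \'etale. The derivative of $\ev$
identifies $\Om|_{H_0}$ with $A_V\W|_{H_0}$, and respects the groupoid
operations wherever these are defined over $H_0$.
\end{prop}

\pf
Call a map $g\colon L\to\W$ from a manifold {\em regular} if locally it
factors smoothly through a word. Regular maps have smooth sides. Products
and inverses of regular maps are regular, and so are $I$ and $J$. Theorem
\ref{thm:lift} gives the following lifting property: if $g$ is regular and
$g(n) = \ev_P(p)$, then near $n$ the map $g$ has a smooth lift to $P$ which
sends $n$ to $p$.

Let $\mathcal{C} = \kappa^{-1}(M)$ be the submanifold of $\Ga$ on which
$\bt$ and $\rt$ are identities. If $c,c'\in\mathcal{C}$ are near $1_x$ and
$\ev(c) = \ev(c')$, then $\bar c\bullet c'$ is near $1_x$ and its value is a
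double identity. So $c = c'$ by $(\ast)$. Thus $\ev$ is injective on an open
neighbourhood $\mathcal{C}_x$ of $1_x$ in $\mathcal{C}$.

Take $\xi = \ev_P(p)$, with top left vertex $x$. Choose a local section of
$\kappa\colon P\to H\times_MV$ through $p$, defined on an open set $O$, and
let $\sigma\colon O\to\W$ be its composite with $\ev_P$. Let $T$ be the set
of $(c,w)\in\mathcal{C}_x\times O$ for which $\ev(c)\cdot\sigma(w)$ is
defined. Since $\kappa\colon\mathcal{C}\to M$ is a submersion, $T$ is a
manifold, of dimension
$$
\dim\mathcal{C}+\dim(H\times_MV)-\dim M = \dim\Ga.
$$
The map $\chi\colon T\to\W$, $(c,w)\mapsto\ev(c)\cdot\sigma(w)$, is regular
and its image contains $\xi$. It is injective, since $\chi(c,w)$ determines
$w$ by means of $\kappa$, and then $\ev(c)$ by (\ref{eq:ratio}).

We claim that for each regular $g$, the set $g^{-1}(\chi(T))$ is open and
$\chi^{-1}g$ is smooth on it. Suppose that $g(n_0) = \chi(c_0,w_0)$. Near
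$n_0$ the map $n\mapsto g(n)/\sigma(\kappa g(n))$ is regular, by
(\ref{eq:ratio}), and its value at $n_0$ is $\ev(c_0)$. It therefore lifts
to a smooth map $n\mapsto c(n)\in\Ga$ with $c(n_0) = c_0$. Since $\ev$
preserves sides, $c(n)$ lies in $\mathcal{C}$, and so in $\mathcal{C}_x$ for
$n$ near $n_0$. Then $g(n) = \chi(c(n),\kappa g(n))$, which proves the
claim.

Taking for $g$ a second map of the form $\chi$, we see that these maps form
an atlas on $\W$, for which the smooth maps into $\W$ are exactly the
regular ones. By the lifting property each $\ev_P$ has local sections
through every point, and so is a submersion. There are countably many words,
so $\W$ is second countable. The corner maps of $\W$ are submersions because
those of the words are, and the structure maps are smooth because they are
regular. Thus $\W$ is a double Lie groupoid.

Finally $\ev$ is a submersion between manifolds of equal dimension, and is a
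morphism for the vertical structures. The last statement follows on
differentiating $\ev\circ m = \ev\,\pr_1*\ev\,\pr_2$.
\boom

\begin{thm}                                        \label{thm:LA}
An \LA-groupoid $\Om$ is integrable if and only if the Lie algebroid
$\Om\to H$ is integrable and the monodromy groups are locally uniformly
discrete. In that case $\W$ integrates $\Om$, and for every double Lie
groupoid $S$, each morphism of \LA-groupoids $\Om\to A_VS$ integrates to a
unique morphism of double Lie groupoids $\W\to S$.
\end{thm}

\pf
Take $H_0 = H$. The conditions are sufficient by \ref{prop:smooth}. The
morphism $\Phi$ of \ref{prop:univ} is then smooth, because each
$\Phi\circ\ev_P$ is smooth and the $\ev_P$ are submersions whose images
cover $\W$.

Conversely, if $\Om = A_VS$ then $S\gpd H$ integrates $\Om\to H$. Apply
\ref{prop:univ} to the identity of $\Om$. The map $\Phi\circ\ev$ is \'etale,
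so $\ev$ is locally injective, and $(\ast)$ follows.
\boom

We can now give the converse to \cite[4.5]{Notions}.

\begin{thm}                                        \label{thm:main}
A double Lie algebroid $(\A;A^H,A^V;M)$ is integrable if and only if
\begin{itemize}
\item[{\rm (a)}] the Lie algebroid $\A\to A^V$ is integrable;
\item[{\rm (b)}] for the \LA-groupoid $\Om$ of\/ {\rm\ref{thm:BCH}}, the Lie
algebroid $\Om\to H$ is integrable;
\item[{\rm (c)}] the monodromy groups of $\Om$ are locally uniformly
discrete.
\end{itemize}
In that case $\W$ integrates $\A$, and each morphism from $\A$ to the double
Lie algebroid of a double Lie groupoid $S$ integrates to a unique morphism
$\W\to S$.
\end{thm}

\pf
Sufficiency and the last statement follow from \ref{thm:BCH} and
\ref{thm:LA}. Conversely let $(S;H',V';M)$ integrate $\A$. Then
$A_VS\gpd A^V$ integrates $\A\to A^V$, which gives (a). By \ref{thm:BCH} the
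identity of $\A$ integrates to a morphism $\Om\to A_VS$. This covers an
\'etale map $H\to H'$, and it is a fibrewise isomorphism because it is the
identity on $A^V$ and on the core. So $\Om\to H$ is integrated by the
pullback of $S\gpd H'$ to $H$, which gives (b). Lastly the map
$\Phi\circ\ev$ of \ref{prop:univ} is \'etale, which gives (c).
\boom

Note that (a) and (b) concern ordinary Lie algebroids. The next result shows
that once the sides are integrable, all three obstructions disappear when
the spaces $Z_x$ are generically zero.

\begin{thm}                                        \label{thm:dense}
Let $\A$ be a double Lie algebroid such that
$(\da_H,\da_V)\colon K\to A^H\oplus A^V$ is injective over a dense subset of
$M$. Then $\A$ is integrable if and only if the Lie algebroids $A^H$ and
$A^V$ are integrable.
\end{thm}

\pf
Necessity is clear, so assume that $A^H$ and $A^V$ are integrable, and let
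$H$ be the ssc integration of $A^H$. By Condition II of \cite{Notions}, the
anchor $\A\to TA^H$ of the vertical structure is a morphism from
$\A\to A^V$ to $TA^H\to TM$, and the latter is integrated by $TH$. An
element in the kernel of this morphism, over a point of $A^V_x$, is the sum
of a zero and a core element $k$ with $\da_Hk = 0$. It is an isotropy
element precisely when also $\da_Vk = 0$. So \ref{prop:debord} shows that
$\A\to A^V$ is integrable, and we obtain $\Om$.

Since $H$ may not be Hausdorff, we next choose a Hausdorff generating
neighbourhood. The exponential map of a connection provides a Hausdorff open
neighbourhood $O$ of $M$, which we may take to be closed under inversion.
Let $O'$ be the union of the identity components of the source fibres of
$O$. This is open; put $H_0 = O'\cup O'^{-1}$. Suppose that $F$ is a map
from $H_0$ to a groupoid which preserves products. For $h\in H$, take a
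fine subdivision $h_0,\dots,h_n$ of a path in the source fibre from an
identity to $h$, and form $F(h_nh_{n-1}^{-1})\cdots F(h_1h_0^{-1})$. This is
independent of the subdivision and, on subdividing a homotopy, of the path.
It defines a morphism on $H$ which agrees with $F$ on $O'$, and hence on
$H_0$. So $H_0$ is generating.

Suppose that $u\in\Om_h$ is annihilated by the anchor, by $\tilde s$ and by
$\tilde t$. Then its product with the zero over $h^{-1}$ lies in $Z_y$,
where $y$ is the target of $h$. The target map is open, so
\ref{prop:debord} applies to
$(\tilde s,\tilde t)\colon\Om|_{H_0}\to A^V\times A^V$. Thus $\Om|_{H_0}$
is integrable and we can form $\Ga$ and $\W$.

It remains to verify $(\ast)$. Let $\gamma$ be near $1_x$, with
$\ev(\gamma) = 1_y$. By \ref{thm:lift}, $(\Ga,1_y)\leq(\Ga,\gamma)$. So
there is a smooth map $z\mapsto\nu(z)\in\Ga$, defined for $z\in M$ near $y$,
with $\nu(y) = \gamma$ and $\ev(\nu(z)) = 1_z$. By (\ref{eq:expZ}),
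$\Exp^{-1}\nu(z)$ lies in $Z_z$. It therefore vanishes for a dense set of
$z$, and so for all $z$. Hence $\gamma = 1_y$.

By \ref{prop:smooth}, $\W$ is a double Lie groupoid and $A_V\W$ agrees with
$\Om$ over a neighbourhood of $M$. The double Lie algebroid of an
\LA-groupoid depends only on such a neighbourhood, so that of $\W$ is $\A$.
\boom

Matched pairs are the double Lie algebroids with $K = 0$
\cite[6.7]{Notions}, and so we have the following.

\begin{cor}
The double Lie algebroid of a matched pair of Lie algebroids $A,B$ is
integrable if and only if $A$ and $B$ are integrable.
\end{cor}

\section{LIE BIALGEBROIDS AND SYMPLECTIC DOUBLE GROUPOIDS}
\label{sect:bi}

Let $(A,A^*)$ be a Lie bialgebroid with anchors $a$ and $a_*$, and consider
the double Lie algebroid $T^*A$ of \cite[5.2]{Notions}. Its core is $T^*M$,
and $\da_H$ and $\da_V$ are, up to sign, the duals of $a_*$ and $a$. Thus
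$Z_x$ is the annihilator of $a(A_x)+a_*(A^*_x)$.

We recall the known global theory. If $A$ is integrable, its ssc integration
$H$ is a Poisson groupoid \cite{MX}. For any Poisson groupoid $H'$ with Lie
bialgebroid $(A,A^*)$, the cotangent groupoid $T^*H'\gpd A^*$ is an
\LA-groupoid with double Lie algebroid $T^*A$ \cite{M99}, \cite{BCH}. In
particular the \LA-groupoid $\Om$ of \ref{thm:BCH} is $T^*H$.

A {\em symplectic double groupoid} is a double Lie groupoid $(S;H',V';M)$
with a symplectic form which is multiplicative for both structures. Its
sides are Poisson groupoids whose Lie bialgebroids are dual up to sign, and
$A_VS\cong T^*H'$ as \LA-groupoids \cite[\S2]{M99}. We say that $S$
{\em integrates} the Lie bialgebroid of $H'$.

\begin{thm}                                        \label{thm:bi}
For a Lie bialgebroid $(A,A^*)$ the following are equivalent.
\begin{itemize}
\item[{\rm (i)}] Some symplectic double groupoid integrates $(A,A^*)$.
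\item[{\rm (ii)}] The double Lie algebroid $T^*A$ is integrable.
\item[{\rm (iii)}] The Lie algebroid $A$ is integrable, its ssc Poisson
groupoid $H$ is an integrable Poisson manifold, and the monodromy groups
$N_x\subseteq T^*_xM$ of $T^*H$ are locally uniformly discrete.
\end{itemize}
When they hold, $\W$ is a symplectic double groupoid with side Poisson
groupoid $H$.
\end{thm}

\pf
By the preceding remarks and \ref{thm:main}, (i) implies (ii) and (ii) is
equivalent to (iii). Assume (iii) and take $H_0 = H$. Then $\Ga$ is the ssc
symplectic groupoid of $H$ \cite{MX}, \cite{CF2}. Its form $\omega$
restricts, along $H$, to the natural pairing between $T^*H$ and $TH$.

The form $m^*\omega-\pr_1^*\omega-\pr_2^*\omega$ on $\Ga_2$ is closed and
multiplicative. Its value on a Lie algebroid element $(u_1,u_2)$ and a
vector $(X_1,X_2)$ tangent to the base is, up to sign,
$$
\langle u_1u_2,X_1X_2\rangle-\langle u_1,X_1\rangle-\langle u_2,X_2\rangle,
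$$
which is zero by the definition of the multiplication in $T^*H$. A closed
multiplicative $2$-form on a source--connected Lie groupoid is determined by
these values \cite[\S3]{BCWZ}. Hence
\begin{equation}                                   \label{eq:omega}
m^*\omega = \pr_1^*\omega+\pr_2^*\omega.
\end{equation}
Pulling back along the morphisms into $\Ga_2$ which give
(\ref{eq:triples}), we obtain $J^*\omega = 0$ and
$\iota^*\omega = -\omega$. Likewise $I^*\omega = 0$ and vertical inversion
reverses $\omega$.

Give each word $P$, and each manifold of arrays, the sum $\omega_P$ of the
pullbacks of $\omega$ from its factors. Strengthen the relation $\leq$ by
requiring the germs to preserve these forms. The proof of \ref{thm:lift}
remains valid. Indeed (\ref{eq:gen}) holds by the multiplicativity of
$\omega$ and by (\ref{eq:omega}), inserted identities contribute zero, and
in \ref{lem:slide} the contributions of $\epsilon$ and its inverse cancel.

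Now let $\sigma\colon L\to P$ and $\sigma'\colon L\to Q$ be smooth maps to
words with $\ev_P\sigma = \ev_Q\sigma'$. The map
$(\sigma,\overline{\sigma'})\colon L\to P\bullet\bar Q$ pulls the form back
to $\sigma^*\omega_P-\sigma'^*\omega_Q$, and its values are vertical
identities. Near a point with value $I_h$, compose it with a
form--preserving germ from $P\bullet\bar Q$ to $(\Ga,I_h)$. Since $\ev$ is
\'etale, the composite takes values in $I(H)$, where $\omega$ pulls back to
zero. So $\sigma^*\omega_P = \sigma'^*\omega_Q$.

As the $\ev_P$ are submersions covering $\W$, there is therefore a unique
$2$-form $\omega_\W$ with $\ev_P^*\omega_\W = \omega_P$ for all $P$. It is
closed. It is multiplicative for both structures, because $\omega_{P*Q}$ and
$\omega_{P\bullet Q}$ are the sums of $\omega_P$ and $\omega_Q$. It is
nondegenerate along $I(H)$, because $\ev$ is \'etale. Now
$\omega_\W^\flat\colon T\W\to T^*\W$ is a morphism of
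$\mathcal{VB}$-groupoids over $\W\gpd H$, and such a morphism is bijective
if it is so over the identities \cite[\S3.1]{BCH}. So $\omega_\W$ is
symplectic. Since $\ev^*\omega_\W = \omega$, it induces the given Poisson
structure on $H$.
\boom

Combining this with \ref{thm:dense} gives the next result.

\begin{cor}                                        \label{cor:bi}
Suppose that $a(A_x)+a_*(A^*_x) = T_xM$ for a dense set of $x\in M$. Then
$(A,A^*)$ is integrated by a symplectic double groupoid if and only if the
Lie algebroids $A$ and $A^*$ are integrable.
\end{cor}

\section{NON--INTEGRABLE EXAMPLES}
\label{sect:ex}

We now show that condition (c) in \ref{thm:main} is independent of (a) and
(b). The idea of rescaling a Poisson structure by a function with a critical
point comes from Weinstein's non--integrable Poisson manifolds
\cite{Weinstein}; see also \cite{CF2}. Here, however, the rescaled Poisson
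manifolds remain integrable.

All manifolds are regarded as real. For complex--valued functions we write
$\{F_1,F_2\} = F_3$ to mean that
$\{\re aF_1,\re bF_2\} = \re abF_3$ for all $a,b\in\C$. The Hamiltonian
vector field of a real function $F$ is $X_F = \{F,\cdot\}$.

Let $G$ be $\C^2$ with the product
$(\alpha,x)(\alpha',x') = (\alpha+\alpha',x+e^\alpha x')$. Let $M = \R$,
with coordinate $\tau$, and let $f$ be a positive smooth function on $M$.
Define $H_f$ to be the bundle of groups $G\times\R$, with the Poisson
structure for which $\tau$ is a Casimir and
$$
\{\alpha,x\} = -fx,\qquad\{\alpha,\alpha\} = \{x,x\} = 0.
$$
Since $\{\alpha+\alpha',x+e^\alpha x'\} = -f(x+e^\alpha x')$, this is a
Poisson groupoid.

The right--invariant vector fields are spanned by $\da_\alpha+x\da_x$ and
$\da_x$. Let $\varepsilon^0,\varepsilon^1$ be the dual frame of $A^*$, where
complex covectors are identified with their real parts. The target map of
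$T^*H_f$ and the bracket of $A^*$ are given by
\begin{equation}                                   \label{eq:target}
\tilde t(d\alpha) = \varepsilon^0,\qquad
\tilde t(dx) = x\varepsilon^0+\varepsilon^1,\qquad
[\varepsilon^0,\varepsilon^1] = -f\varepsilon^1.
\end{equation}
So the ssc integration $V_f$ of $A^*$ is $\C^2\times\R$ with
$(\beta,y)(\beta',y') = (\beta+\beta',y+e^{f\beta}y')$. The right--invariant
vector fields of $\varepsilon^0$ and $\varepsilon^1$ are
$\da_\beta+fy\da_y$ and $\da_y$, and the left--invariant vector field of
$\varepsilon^0$ is $\da_\beta$. The dual Poisson structure has $\tau$ as a
Casimir, $\{\beta,y\} = \pm y$ and $\{\beta,\beta\} = \{y,y\} = 0$; the sign
will play no role.

The Poisson structure on $V_f$ is linear, and that on $H_f$ is linear in the
coordinates $(\alpha/f,x,\tau)$. Thus both are integrable Poisson manifolds.
The same is true of a fibre product $H_f\times_MH_g$, for a second positive
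function $g$. In each case $Z_\tau = \R\,d\tau$.

\begin{prop}                                       \label{prop:period}
Let $H$ be $H_f$ or $H_f\times_MH_g$. If the \LA-groupoid $T^*H$ is
integrable, then for all $\tau$,
$$
4\pi^2\,\frac{f'(\tau)}{f(\tau)^2}\,d\tau\in N_\tau.
$$
\end{prop}

\pf
By \ref{thm:LA} and \ref{thm:bi}, $\W$ is a symplectic double groupoid. For
a function $F$ on $H$, the vector field $X_{F\circ\tp}$ is the
right--invariant field of $dF$ on $\W\gpd H$, and $X_{F\circ\bt}$ is, up to
sign, the left--invariant field. Functions of $\tp$ commute with functions
of $\bt$. On $\W$ write $x$ for $x\circ\tp$ and $y$ for $y\circ\lf$, using
the coordinates of $H_f$ and $V_f$, and put
$$
\lambda = \alpha\circ\tp-\alpha\circ\bt,\qquad u = 1+fxy.
$$
Now $\lf$ is a morphism from $\W\gpd H$ to $V$ with derivative $\tilde t$.
So (\ref{eq:target}) and the formulas for the invariant vector fields on
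$V_f$ give $\{x,y\} = u$, $\{\alpha\circ\tp,y\} = fy$ and
$\{\alpha\circ\bt,y\} = 0$. Altogether,
\begin{equation}                                   \label{eq:brackets}
\{x,y\} = u,\quad\{\lambda,x\} = -fx,\quad\{\lambda,y\} = fy,\quad
\{x,x\} = \{y,y\} = 0,
\end{equation}
and $\tau$ commutes with $x$, $y$ and $\lambda$.

We use the Hamiltonian flows on $\W$ of the functions
$$
\re ax,\qquad\re by,\qquad\tau,\qquad h = \re(2\pi i\lambda)/f,
$$
where $a,b\in\C$. They are tangent to the level sets of $\tau$. These level
sets are Hausdorff, since the diagonal in each is defined by the closed
conditions $\kappa\eta = \kappa\xi$ and $\eta/\xi = 1_\tau$. An invariant
vector field on a Lie groupoid is complete if its projection to the base is.
The Hamiltonian fields of $\re ax$, $\tau$ and $\re(2\pi i\alpha)/f$ on $H$,
and that of $\re by$ on $V$, are complete by inspection. Since $X_h$ is the
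sum of commuting right-- and left--invariant fields, all four flows are
complete. By (\ref{eq:brackets}) the first two satisfy
$$
(\dot x,\dot y,\dot\lambda) = (0,\,au,\,afx)\qquad\mbox{and}\qquad
(\dot x,\dot y,\dot\lambda) = (-bu,\,0,\,-bfy)
$$
respectively. Both therefore preserve the function $w = e^{-\lambda}u$.

Fix $\tau_0$ and let $p = 1_{\tau_0}$. Let $\psi$ be the time--one flow of
$\re(-y)$, followed by that of $\re(2\pi ix/f(\tau_0))$, followed by that of
$\re y$. Put $q = \psi(p)$. Starting from $p$, the values of
$(x,y,\lambda)$ after the three stages are
$$
(1,0,0),\qquad(1,0,2\pi i),\qquad(0,0,2\pi i);
$$
in the second stage $x = 1$ and $\dot u = 2\pi iu$, so that $u$ returns to
$1$.

We have $d\lambda = 0$ at $p$. For $\lambda$ vanishes on $I(H)$, and the
anchor of $T^*H$ is zero at $1_{\tau_0}$. Also $du = 0$ wherever
$x = y = 0$. So $dw = 0$ at $p$. Since $w\circ\psi = w$, we have $dw = 0$ at
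$q$, and hence $d\lambda = 0$ at $q$. It follows that
$$
dh(p) = 0,\qquad dh(q) = -4\pi^2\,d(1/f) = c\,d\tau,
\qquad\mbox{where}\quad c = 4\pi^2f'(\tau_0)/f(\tau_0)^2.
$$

Let $\theta_s$ be the flow of $\tau$ and $\phi$ the time--one flow of $h$.
Since $\theta_s$ preserves $h$ and $\tau$, we have $X_h = cX_\tau$ along the
whole $\theta$-orbit of $q$. Thus $\phi(p) = p$ and
$\phi(q) = \theta_c(q)$. On the other hand, along the flow of $h$ we have
$\dot x = -2\pi ix$ and $\dot y = 2\pi iy$. So $\phi$ is a symplectomorphism
which preserves $x$ and $y$, and it therefore commutes with $\psi$. The same
is true of $\theta_c$. Hence
$$
\psi(\theta_c(p)) = \theta_c(q) = \phi(\psi(p)) = \psi(\phi(p)) = \psi(p),
$$
and $\theta_c(p) = p$. But $\theta_c(p) = \ev(\exp(c\,d\tau))$.
\boom

\begin{thm}                                        \label{thm:counter}
Let $f = 1+\tau^2$. The Poisson groupoids $H_f$ and $V_f$ have dual Lie
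bialgebroids and are both integrable as Poisson manifolds. However no
symplectic double groupoid integrates the Lie bialgebroid of $H_f$, and
neither the \LA-groupoid $T^*H_f$ nor its double Lie algebroid is
integrable.
\end{thm}

\pf
By \ref{thm:LA} and \ref{thm:bi}, any of these integrations would make
$T^*H_f$ integrable, with locally uniformly discrete monodromy groups. But
then \ref{prop:period} shows that $N_\tau$ contains
$8\pi^2\tau(1+\tau^2)^{-2}\,d\tau$, which is nonzero for $\tau\neq0$ and
tends to zero with $\tau$.
\boom

This answers both questions of \cite[\S1]{Stefanini}. In
\ref{thm:counter} it is the uniformity in (c) which fails. Our last result
shows that discreteness can fail at a single point. Thus Lie's third
theorem, which holds for Lie algebras and for Lie bialgebras, is false for
double Lie algebroids over a point.

\begin{thm}                                        \label{thm:point}
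There is a double Lie algebroid over a point, with sides of dimension $8$
and core of dimension $1$, which satisfies {\rm (a)} and {\rm (b)} of\/
{\rm\ref{thm:main}} but is not integrable.
\end{thm}

\pf
Take $f = e^\tau$, $g = \sqrt2\,e^\tau$ and $H = H_f\times_MH_g$. Then
$H = G\times G\times\R$, with a Poisson tensor of the form $e^\tau\Pi$. The
restriction $\Om_\tau$ of $T^*H$ to $G\times G\times\{\tau\}$ is an ssc
\LA-groupoid over a group, with core $\R\,d\tau$. It is integrable as a Lie
algebroid, being the restriction of an integrable Lie algebroid to an
invariant submanifold. Let $\A$ be the double Lie algebroid of $\Om_0$. Then
$\A$ satisfies (a) and (b).

In $\Om_\tau$ the element $d\tau$ is central with zero anchor. For $1$-forms
$\mu,\mu'$ on $G\times G$, the anchor is $e^\tau\Pi^\#\mu$ and the bracket
is $e^\tau([\mu,\mu']_\Pi+\Pi(\mu,\mu')\,d\tau)$. So multiplication by
$e^\tau$ is an isomorphism of \LA-groupoids $\Om_\tau\to\Om_0$. Further,
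$H$, $V$, $\Ga$ and $\Ga_2$, and therefore $\W$, are the disjoint unions
over $\tau$ of the corresponding objects for the $\Om_\tau$. Hence the
monodromy groups of $T^*H$ are $N_\tau = e^{-\tau}N_0$, where $N_0$ is the
monodromy group of $\Om_0$.

Suppose that $\A$ is integrable. By \ref{thm:main}, $N_0$ is discrete. So
the $N_\tau$ are locally uniformly discrete, and $T^*H$ is integrable by
\ref{thm:LA}. Applying \ref{prop:period} to each of the two factors, we find
that $N_0$ contains both $4\pi^2\,d\tau$ and $(4\pi^2/\sqrt2)\,d\tau$. These
generate a dense subgroup of $\R\,d\tau$, which is a contradiction.
\boom

\end{document}
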